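\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CC}{\mathbb C}

\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Webs and Satake Bases in Types $B_2$ and $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tensor invariants of a rank two simple group have a basis of non-elliptic webs, due to Kuperberg, and a basis indexed by the top components of a space of polygons in the affine Grassmannian. Fontaine, Kamnitzer, and Kuperberg related the two bases for $SL_3$ and raised the problem of doing so in types $B_2$ and $G_2$. We solve this problem.

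There are two main results. The first is that a generic polygon of a top component bounds, in the affine building, an embedded copy of the dual complex of exactly one non-elliptic web. The embedding is unique, it preserves weight-valued distances, and the resulting map from components to webs is a bijection.

The second is that the change of basis is unitriangular when webs are ordered by area. The order by boundary distances, which works for $SL_3$, fails for $G_2$. The bijection and the unitriangularity extend to tensor products of arbitrary irreducible representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Diskoids}\label{sec:def}
This paper is about planar complexes glued from a few Euclidean tiles. Let $H$ be the complex group $Sp_4$ (type $B_2$) or $G_2$, and let $V_\lambda$ be its irreducible representation of highest weight $\lambda$. Number the fundamental weights so that $V=V_{\omega_1}$ has dimension $4$ or $7$, and $V_{\omega_2}$ has dimension $5$ or $14$. Scale the weight plane so that $|\omega_1|=1$. Then $|\omega_2|=\sqrt2$ or $\sqrt3$.

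There are two \emph{tiles} in each type, shown in Figure \ref{fig:tiles}. The \emph{plain tile} is the unit square in type $B_2$ and the unit equilateral triangle in type $G_2$. The \emph{fork} is the triangle with sides $1,1,|\omega_2|$. Edges of length $1$ are \emph{short} and have weight $\omega_1$. Edges of length $|\omega_2|$ are \emph{long} and have weight $\omega_2$.

\begin{Def}\label{def:diskoid}
Let $\vec\lambda=(\lambda^1,\ldots,\lambda^n)$ be a sequence of fundamental weights. A \emph{diskoid of type $\vec\lambda$} is a finite contractible cell complex $D$ in the oriented plane, made of short edges, long edges and tiles, with the following properties.
\begin{enumerate}
\item The walk $p_0,p_1,\ldots,p_n=p_0$ around the outer face, begun at a marked corner, has edge weights $\lambda^1,\ldots,\lambda^n$.
\item Every long edge borders the outer face.
\item The angles at every interior vertex add up to at least $2\pi$.
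\end{enumerate}
Diskoids are taken up to isotopy. A diskoid is \emph{short} if every $\lambda^i$ is $\omega_1$.
\end{Def}

An edge need not belong to a tile, so trees are allowed. Condition (3) says that $D$ is CAT(0), and we include it in the word diskoid. We write $\area(D)$ for the Euclidean area. In type $G_2$ it is proportional to the number of tiles.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.5]
\draw[gray] (0,0)--(1,1) (1,0)--(0,1);
\draw[thick] (0,0) rectangle (1,1);
\begin{scope}[xshift=2.1cm]
\draw[gray] (0,0)--(0,.707);
\draw[thick] (-.707,0)--(0,.707)--(.707,0)--cycle;
\end{scope}
\begin{scope}[xshift=4cm]
\draw[gray] (0,0)--(.75,.433) (1,0)--(.25,.433) (.5,0)--(.5,.866);
\draw[thick] (0,0)--(1,0)--(.5,.866)--cycle;
\end{scope}
\begin{scope}[xshift=6.3cm]
\draw[gray] (0,0)--(0,.5) (-.433,.25)--(-.289,0)--(0,.5)--(.289,0)--(.433,.25);
\draw[thick] (-.866,0)--(0,.5)--(.866,0)--cycle;
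\end{scope}
\end{tikzpicture}
\caption{The tiles of type $B_2$ (left) and $G_2$ (right), divided into alcoves.\label{fig:tiles}}
\end{figure}

The planar duals of diskoids are Kuperberg's \emph{non-elliptic webs} \cite{Kup}. The web dual to $D$ evaluates to a vector
\begin{align*}
w_D\in\Inv(\vec\lambda)=(V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^n})^H,
\end{align*}
and these vectors form a basis. Kuperberg's minimal cut weights give a weight-valued distance $d_D$ on the vertices of $D$, which we define in \S\ref{sec:distances}.

\subsection{Polygons in the Affine Building}
Let $Gr$ be the affine Grassmannian of the Langlands dual group of $H$, with base point $o$ and weight-valued distance $d$. The \emph{polygon space}, or Satake fiber, is
\begin{align*}
\Poly(\vec\lambda)=\{(L_0,\ldots,L_n)\in Gr^{n+1}\mid L_0=L_n=o,\ d(L_{i-1},L_i)\leq\lambda^i\}.
\end{align*}
Its dimension is at most the height $N$ of $\lambda^1+\cdots+\lambda^n$, and its $N$-dimensional components are called \emph{top components}. By the geometric Satake correspondence their classes $[Z]$ form a second basis of $\Inv(\vec\lambda)$, the \emph{Satake basis}.

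The points of $Gr$ are the special vertices of a two-dimensional affine building $\Delta$. Let $\Emb(D)$ be the variety of injective maps $D\to\Delta$ that are isometric on each cell, take vertices to $Gr$, and take $p_0$ to $o$. Such a map $f$ has a boundary polygon $\partial f=(f(p_0),\ldots,f(p_n))$. In \S\ref{sec:geometry} we prove the following, as Theorem \ref{thm:geometry}.

\begin{ThmA}
For every diskoid $D$ of type $\vec\lambda$, the variety $\Emb(D)$ is smooth and $\partial$ maps it isomorphically onto a dense open subset of a top component $Z_D$ of $\Poly(\vec\lambda)$. The map $D\mapsto Z_D$ is a bijection from diskoids to top components. A generic $f\in\Emb(D)$ satisfies $d(f(x),f(y))=d_D(x,y)$ for all vertices $x,y$ of $D$.
\end{ThmA}

In particular, all of the generic distances $d(L_i,L_j)$ on a component can be read from its web.

The proof does not construct embeddings by hand. We first show that if $[Z]$ occurs in $w_D$, then every polygon of $Z$ bounds a possibly degenerate copy of $D$. Since the change of basis is invertible, this matches diskoids with components so that distances on a component are bounded by distances in its diskoid. Each distance has the same distribution over components as over diskoids, so the bounds are equalities. This rules out degeneration. Uniqueness comes from the vanishing of $H_2(\Delta)$. Smoothness is the technical part, and its proof is postponed to \S\ref{sec:proof}.

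\subsection{The Change of Basis}
The vectors $w_D$ depend on a scalar for each kind of strand and each kind of vertex. We fix these four scalars by requiring that $[Z_D]$ have coefficient $1$ in $w_D$ when $D$ is a single edge or a single tile. The main result of \S\ref{sec:basis} is Theorem \ref{thm:unitriangular}.

\begin{ThmB}
For every diskoid $D$ there are scalars $c_{D,D'}$ such that
\begin{align*}
w_D=[Z_D]+\sum_{\area(D')<\area(D)}c_{D,D'}\,[Z_{D'}].
\end{align*}
\end{ThmB}

Theorem \ref{thm:clasped} extends the bijection and this expansion to arbitrary dominant weights $\lambda^i$.

\subsection{Relation to Earlier Work}
For $SL_3$ the analogues of Theorems A and B are due to Fontaine, Kamnitzer, and Kuperberg \cite{FKK}. The idea of mapping the dual of a web to the building, and of locating the web vector on the image of this configuration space, is theirs. At the end of their paper they propose types $B_2$ and $G_2$ and name two obstacles. The building has vertices outside $Gr$, and not every fundamental weight is minuscule. Their comparison of webs with cycles uses smooth convolution varieties, and $G_2$ has no nonzero minuscule weight.

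The statement itself also has to change. For $SL_3$ the change of basis is triangular with respect to the distances between boundary vertices. In type $G_2$ this is false already for $n=4$ (Remark \ref{rem:order}), which is why Theorem B uses area.

Later work on this comparison has concerned type $A$. Fontaine \cite{Fon} constructed $SL_m$ webs that are unitriangular to the Satake basis. Akhmejanov \cite{Akh} recovered the $SL_3$ diskoid from convex hulls of a generic polygon, and Hagemeyer \cite{Hag} related reduced $SL_4$ webs to disks of least area. For all groups, Goncharov and Shen \cite{GS} indexed top components by tropical points, and Baumann, Gaussent, and Littelmann \cite{BGL} studied the Satake basis.

As in \cite{FKK,Fon}, we pass from boundary distances to interior distances by extending geodesics. The passage from stresses to functions on tiles in \S\ref{sec:proof} is modelled on the Maxwell--Cremona correspondence for planar frameworks.

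\section{Diskoids and Components of Polygon Spaces}\label{sec:geometry}
We recall the Satake basis in \S\ref{sec:satake} and describe how tiles sit in the building in \S\ref{sec:building}. In \S\ref{sec:webs} we bound the support of a web vector, and in \S\ref{sec:distances} we study distances in a diskoid. These are combined in \S\ref{sec:main} to prove Theorem A.

\subsection{The Affine Grassmannian and the Satake Basis}\label{sec:satake}
Let $G$ be the dual group of $H$, so $G=SO_5$ or $G_2$. Put $\mathcal K=\CC((t))$, $\mathcal O=\CC[[t]]$ and $Gr=G(\mathcal K)/G(\mathcal O)$. The $G(\mathcal K)$-orbit of a pair $(L,L')$ is labelled by a dominant weight $d(L,L')$ of $H$. This distance is symmetric, since $-1$ lies in the Weyl group. It satisfies the triangle inequality in the dominance order.

The simple roots of $H$ are $\alpha_1=2\omega_1-\omega_2$ and $\alpha_2=2\omega_2-2\omega_1$ or $2\omega_2-3\omega_1$. Write $\hgt(\mu)$ for the sum of the coefficients of $\mu$ in the simple roots. The points at distance $\mu$ from $o$ form a $G(\mathcal O)$-orbit of dimension $2\hgt(\mu)$ with connected stabilizers.

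For a sequence $\vec\lambda$ of dominant weights let $N=\hgt(\sum\lambda^i)$ and
\begin{align*}
Y(\vec\lambda)=\{(L_0,\ldots,L_n)\mid L_0=o,\ d(L_{i-1},L_i)\leq\lambda^i\}.
\end{align*}
This is a projective variety of dimension $2N$. The locus $Y^\circ(\vec\lambda)$ where all $d(L_{i-1},L_i)=\lambda^i$ is smooth and open. We write $\IC$ for intersection complexes with complex coefficients and $H^*_T$ for cohomology with supports in $T$.

\begin{Thm}[\cite{MV}, see also \cite{Hai}]\label{thm:satake}
The category of $G(\mathcal O)$-equivariant perverse sheaves on $Gr$ is monoidally equivalent to that of finite-dimensional representations of $H$. The pushforward of $\IC$ along $L_n:Y(\vec\lambda)\to Gr$ corresponds to $\bigotimes V_{\lambda^i}$. A fiber of this map over a point at distance $\mu$ from $o$ has dimension at most $N-\hgt(\mu)$. Its components of that dimension meet $Y^\circ(\vec\lambda)$, and their number is the multiplicity of $V_\mu$ in $\bigotimes V_{\lambda^i}$. Restriction to $Y^\circ(\vec\lambda)$ is an isomorphism
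\begin{align*}
\Inv(\vec\lambda)=H^0_{\Poly(\vec\lambda)}(Y(\vec\lambda),\IC)\longrightarrow H^{BM}_{2N}(\Poly(\vec\lambda)\cap Y^\circ(\vec\lambda)).
\end{align*}
\end{Thm}

The last isomorphism defines the Satake basis. Say that $v\in\Inv(\vec\lambda)$ is \emph{supported on} a closed set $T\subseteq\Poly(\vec\lambda)$ if it lifts to $H^0_T(Y(\vec\lambda),\IC)$. In that case $[Z]$ can occur in $v$ only if $Z\subseteq T$.

Let $m_k(\mu)$ be the multiplicity of $V_\mu$ in $V^{\otimes k}$.

\begin{Lem}\label{lem:count}
Let $\vec\lambda=(\omega_1,\ldots,\omega_1)$ and $0\leq i<j\leq n$. The number of top components on which $d(L_i,L_j)$ is generically $\mu$ is $m_{j-i}(\mu)\,m_{n-j+i}(\mu)$.
\end{Lem}
\begin{proof}
Moving the base point of a polygon permutes the top components. This is the geometric rotation of \cite{FK}; see \cite{BGL} for arbitrary weights. So assume $i=0$. The polygons with $d(o,L_j)=\mu$ form an equivariant bundle over an orbit of dimension $2\hgt(\mu)$. The fiber is a product of two of the fibers in Theorem \ref{thm:satake}. It has dimension at most $N-2\hgt(\mu)$, with $m_j(\mu)m_{n-j}(\mu)$ components of that dimension. The connected stabilizer preserves each of them.
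\end{proof}

\subsection{Tiles in the Building}\label{sec:building}
The building $\Delta$ of $G(\mathcal K)$ is a two-dimensional CAT(0) simplicial complex whose apartments are copies of the weight plane. We call its triangles \emph{alcoves} and its edges \emph{panels}. A subset isometric to a convex Euclidean polygon lies in an apartment \cite[\S11]{AB}.

In type $B_2$ the walls of an apartment are the sides and diagonals of the unit squares. The non-special vertices are the \emph{centers} of these squares. The link of a center is a complete bipartite graph, and any two vertices in it are at distance at most $\omega_2$.

In type $G_2$ an apartment is the barycentric subdivision of the tiling by unit triangles. We call the special vertices \emph{points}, the midpoints of short edges \emph{lines}, and the centers of triangles \emph{planes}. The link of a line is complete bipartite, so every point on a line lies in every plane through that line. The link of a plane is the incidence graph of a projective plane. Hence two points of a plane are at distance at most $\omega_1$. The link of a point is a generalized hexagon, so two short edges at a point meet at a multiple of $\pi/3$.

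A \emph{flat tile} is a congruent copy of a tile, lying in an apartment, with its vertices in $Gr$. It is a union of alcoves as in Figure \ref{fig:tiles}. We regard a path with steps of length $0$, $\omega_1$ or $\omega_2$ as a simplicial $1$-chain, by joining consecutive points with geodesics.

\begin{Lem}\label{lem:tiles}
\begin{enumerate}
\item If $d(x,y)=d(y,z)=\omega_1$ and $d(x,z)=\omega_2$, then $x,y,z$ span a flat fork.
\item In type $B_2$, a closed path of four steps $\omega_1$ spans a flat square unless two opposite vertices coincide. In type $G_2$, a closed path of three steps $\leq\omega_1$ spans a flat triangle unless its vertices lie on a line. In the exceptional cases the path is zero as a $1$-chain.
\item Flat tiles of one kind, with labelled vertices, form one $G(\mathcal K)$-orbit. The plain tiles with a given side form a smooth irreducible variety of dimension $3$. The forks with a given long side form one of dimension $1$.
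\end{enumerate}
\end{Lem}
\begin{proof}
(1) In type $B_2$ the two short edges are panels, so they lie in an apartment. In type $G_2$ the angle at $y$ is at most the comparison angle $2\pi/3$. If it were $0$ or $\pi/3$, the lines $xy$ and $yz$ would lie in a plane and $d(x,z)\leq\omega_1$. So the angle equals the comparison angle, and the triangle is flat by \cite[II.2.9]{BH}.

(2) Let $x,y,z,y'$ be a closed path of type $B_2$ with $x\neq z$ and $y\neq y'$. If $d(x,z)=2\omega_1$, then $y$ and $y'$ would both be the midpoint of $xz$. So $d(x,z)=\omega_2$. By (1) the four vertices form a $4$-cycle in the link of this midpoint, and so span a flat square. In type $G_2$, if the three points are distinct, then each angle is $0$ or $\pi/3$. An angle $\pi/3$ gives a flat triangle as in (1), and an angle $0$ puts all three points on a line. In the exceptional cases the path lies in a tree.

(3) The extended affine Weyl group is transitive on the labelled tiles of one kind in an apartment. Thus the tiles with a given side form an orbit of the connected stabilizer of that side. The dimension of this orbit is the number of half-apartments that contain the side but not the tile. One is bounded by the wall through the side. For a fork there is no other. For a plain tile there are two more, bounded by the walls that bisect the angles at the ends of the side.
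\end{proof}

A \emph{filling} of a diskoid $D$ is a map $f$ from its vertices to $Gr$ such that $f(p_0)=o$ and $d(f(x),f(y))\leq\omega$ for each edge $xy$ of weight $\omega$. Fillings form a projective variety $\Fill(D)$ with a boundary map $\partial:\Fill(D)\to\Poly(\vec\lambda)$.

If all edges have full length and all tiles are flat, then $f$ extends to a simplicial map from the alcove subdivision of $D$ to $\Delta$. It is an \emph{embedding} if this map is injective. By Lemma \ref{lem:tiles} flatness is an open condition. So is injectivity, because the images of the new vertices depend algebraically on $f$. Hence $\Emb(D)$ is open in $\Fill(D)$.

\begin{Lem}\label{lem:area}
Let $D$ and $D'$ have the same type, and let $f\in\Fill(D)$ and $f'\in\Emb(D')$ satisfy $\partial f=\partial f'$. Then $\area(D')\leq\area(D)$. If equality holds, then $D=D'$ and $f=f'$.
\end{Lem}
\begin{proof}
The long edges of $D$ lie on the boundary, so they have full length under $f$. By Lemma \ref{lem:tiles}, the boundary of each tile of $D$ maps either to the boundary of a flat tile or to the zero chain. Let $z$ be the sum of these oriented flat tiles, and let $z'$ be the fundamental chain of $f'(D')$. These $2$-chains have the same boundary. Since $\Delta$ is contractible of dimension two, $z=z'$. The alcoves of $D'$ have distinct images, and the inequality follows.

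In the case of equality every tile of $D$ is flat, and $f$ and $f'$ match the oriented alcoves of $D$ with those of $D'$. Each panel of a subdivided diskoid has two sides, each belonging to an alcove or to the outer face, and the two sides induce opposite orientations. We have a bijection between the sides in $D$ and the sides in $D'$ that respects faces and commutes with the maps to oriented panels of $\Delta$. For $D'$ this map is injective. So in both complexes two sides are glued exactly when their images are opposite. The subdivided complexes are therefore isomorphic over $\Delta$, compatibly with the boundary walks. The subdivision and its vertex types determine the short edges, and the boundary walk determines the long ones. Hence $D=D'$ and $f=f'$.
\end{proof}

\subsection{Web Vectors and Their Supports}\label{sec:webs}
Every diskoid $D$ other than a point arises from a smaller diskoid $D'$ by one of two \emph{moves}.
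\begin{enumerate}
\item[(I)] Attach a pendant edge at a corner.
\item[(II)] Attach a tile along consecutive short steps of the boundary walk, so that exactly one side of the tile is a new edge.
\end{enumerate}
Indeed, if $D$ has a fork, remove it together with its long side. If $D$ has only plain tiles, remove one that borders the outer face, together with one such side. Otherwise $D$ is a tree.

In the dual web, move (I) inserts a cup $\CC\to V_\omega\otimes V_\omega$. Move (II) applies a vertex, which is a map $V\otimes V\to V_{\omega_2}$ for a fork, $V\otimes V\to V$ for a triangle, and $V^{\otimes3}\to V$ for a square. Thus in each type there are four fixed morphisms $\phi$ such that
\begin{align}\label{eq:move}
w_D=(1\otimes\phi\otimes1)\,w_{D'}.
\end{align}
Rescaling them multiplies each $w_D$ by a nonzero scalar. Until \S\ref{sec:diagonal} the scaling is arbitrary.

\begin{Thm}[{\cite[\S6]{Kup}}]\label{thm:webbasis}
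The vectors $w_D$, for $D$ of type $\vec\lambda$, form a basis of $\Inv(\vec\lambda)$.
\end{Thm}

\begin{Prop}\label{prop:support}
The vector $w_D$ is supported on $\partial\Fill(D)$.
\end{Prop}
\begin{proof}
Induct on the number of moves. Write $Y'$ and $Y$ for the path spaces of the types of $D'$ and $D$. A move replaces one stretch of the boundary walk by another with the same ends. Let $\widehat Y$ be the path space in which this stretch is a single step, bounded by the larger of the two total weights. There are proper maps
\begin{align*}
Y'\xrightarrow{\ \pi'\ }\widehat Y\xleftarrow{\ \pi\ }Y
\end{align*}
that remember only the ends of the stretch. The twisted product of $\phi$ with the identity on the other factors is a morphism $\widehat\phi:\pi'_*\IC\to\pi_*\IC$ on $\widehat Y$. Its pushforward to $Gr$ is $1\otimes\phi\otimes1$. For $T'=\partial\Fill(D')$ we get maps
\begin{align*}
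H^0_{T'}(Y',\IC)\to H^0_{\pi'(T')}(\widehat Y,\pi'_*\IC)\xrightarrow{\ \widehat\phi\ }H^0_{\pi'(T')}(\widehat Y,\pi_*\IC)=H^0_{\pi^{-1}\pi'(T')}(Y,\IC)
\end{align*}
that lift (\ref{eq:move}). By the definition of a filling, $\pi^{-1}\pi'(T')=\partial\Fill(D)$.
\end{proof}

\subsection{Distances in a Diskoid}\label{sec:distances}
Define linear forms on the weight plane by
\begin{align*}
\ell_1(\omega_1)=1,\quad\ell_1(\omega_2)=2,\qquad\ell_2(\omega_1)=2,\quad\ell_2(\omega_2)=\begin{cases}2&\text{in type }B_2,\\3&\text{in type }G_2.\end{cases}
\end{align*}
Each vanishes on one simple root and is positive on the other. So $\ell_1\circ d$ and $\ell_2\circ d$ are metrics on $Gr$, and together they determine $d$.

Let $D$ be short. A \emph{diagonal} of $D$ is a diagonal of a square, or the long diagonal of a rhombus made of two triangles. Give it weight $\omega_2$. A \emph{path} consists of edges and diagonals, and its weight is the sum of theirs. Let $\delta_k(x,y)$ be the least value of $\ell_k$ on the weight of a path from $x$ to $y$, and define $d_D(x,y)$ by
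\begin{align*}
\ell_k(d_D(x,y))=\delta_k(x,y),\qquad k=1,2.
\end{align*}
Note that $\delta_1$ is the graph distance in $D$.

For a general $D$, glue a new fork onto each long step of the boundary walk. Two forks with a common long side make a square or a rhombus, which we retile with plain tiles. The angles at interior vertices are unchanged. The result is a short diskoid $D^\sharp$, whose alcove subdivision contains that of $D$. We let $d_D$ be the restriction of $d_{D^\sharp}$.

Paths are dual to Kuperberg's cut paths. We need the following count, which comes from his decomposition of a basis web along a minimal cut into two clasped basis webs.

\begin{Thm}[{\cite[\S6]{Kup}}, see also \cite{Wes} for $G_2$]\label{thm:cuts}
Let $0\leq i<j\leq n$. In a short diskoid, the weights of the paths from $p_i$ to $p_j$ have a least element in the dominance order, which is therefore $d_D(p_i,p_j)$. The number of short diskoids with $n$ boundary steps and $d_D(p_i,p_j)=\mu$ is $m_{j-i}(\mu)\,m_{n-j+i}(\mu)$.
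\end{Thm}

We also use standard properties of the graphs of CAT(0) square and triangle complexes, which are median and bridged respectively \cite{Che,JS}. Fix a vertex $p$, and call a neighbor of $y$ a \emph{parent} of $y$ if it is closer to $p$ in the graph.
\begin{itemize}
\item In a square complex the graph is bipartite, and any two parents of $y$ span a square with $y$. A vertex outside a square is at distance at least $3$ from some vertex of that square.
\item In a triangle complex any three mutually adjacent vertices span a triangle, and no four are mutually adjacent. The parents of $y$ are mutually adjacent. A neighbor of $y$ at the same distance from $p$ is adjacent to a parent of $y$.
\end{itemize}

\begin{Lem}\label{lem:extend}
Let $D$ be short and $k\in\{1,2\}$. For any vertices $x,y$ there are boundary vertices $p,q$ with
$\delta_k(p,q)=\delta_k(p,x)+\delta_k(x,y)+\delta_k(y,q)$.
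\end{Lem}
\begin{proof}
It suffices to show that for any vertex $p$ and any interior vertex $y$, some $y'\neq y$ satisfies $\delta_k(p,y')=\delta_k(p,y)+\delta_k(y,y')$. We can then prolong a geodesic at both ends until it reaches the boundary.

Let $k=1$. In a square complex $y$ has at least four neighbors and at most two parents, and the other neighbors are farther from $p$. In a triangle complex $y$ has at least six neighbors. Those not farther from $p$ lie in a run of at most four, so two consecutive neighbors are farther.

Let $k=2$. Cone each tile from its center. Onto each step of the boundary walk glue one more copy of the resulting small triangle, and call its apex a center as well. Now erase the edges of $D$, and in type $G_2$ join the two centers next to each erased edge. This gives a complex $D^*$ of small squares or small equilateral triangles. Its interior vertices are the interior vertices of $D$ and the centers of tiles. Up to scale it is again a short diskoid.

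The graph distance of $D^*$ restricts to $\delta_2$. Indeed, an edge or diagonal of weight $\omega$ can be replaced by $\ell_2(\omega)$ edges of $D^*$. The converse is clear in type $B_2$. In type $G_2$, if a path visits three centers in a row, the middle one can be replaced by a vertex of $D$. A shortest path then breaks into pieces with one or two centers, which give edges and diagonals.

By the case $k=1$ for $D^*$, the vertex $y$ has a neighbor $c$ farther from $p$. It is the center of a tile, so it has a farther neighbor in turn. We may take this to be a vertex $y'$ of $D$. In type $B_2$ all neighbors of $c$ are such vertices, and in type $G_2$ one of any two consecutive neighbors is.
\end{proof}

\begin{Cor}\label{cor:isometry}
Let $D$ be short, and let $f\in\Fill(D)$ satisfy $\ell_k(d(f(x),f(y)))\leq\delta_k(x,y)$ for all $x,y$. If equality holds for boundary vertices, then it holds for all vertices.
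\end{Cor}
\begin{proof}
Apply the triangle inequality to $f(p),f(x),f(y),f(q)$, with $p,q$ from Lemma \ref{lem:extend}.
\end{proof}

\subsection{The Bijection with Components}\label{sec:main}
We can now show that embeddings exist.

\begin{Prop}\label{prop:existence}
For every short diskoid $D$ there is a top component whose generic polygon is $\partial f$ for an embedding $f$ of $D$ with $d(f(x),f(y))=d_D(x,y)$ for all vertices $x,y$.
\end{Prop}
\begin{proof}
The matrix expressing the web basis in the Satake basis has nonzero determinant. So there is a bijection $D\mapsto Z(D)$ such that $[Z(D)]$ occurs in $w_D$. By Proposition \ref{prop:support}, a generic polygon $(L_0,\ldots,L_n)$ of $Z(D)$ is $\partial f$ for some filling $f$ of $D$.

\emph{The first metric.} Since $\delta_1$ is the graph distance, $f$ does not increase it. In particular
\begin{align}\label{eq:ineq}
\ell_1(d(L_i,L_j))\leq\ell_1(d_D(p_i,p_j)).
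\end{align}
By Lemma \ref{lem:count} and Theorem \ref{thm:cuts}, the two sides have the same sum over all $D$. So (\ref{eq:ineq}) is an equality for all $D,i,j$. By Corollary \ref{cor:isometry}, $f$ preserves $\delta_1$. In particular it is injective on vertices, and all edges have full length.

\emph{The tiles are flat.} In type $B_2$ this follows from Lemma \ref{lem:tiles}. In type $G_2$, suppose that a triangle $uvx$ maps into a line. If it shares a side with another triangle, say $uvy$, then the four images lie in a plane. This contradicts $\delta_1(x,y)=2$.

Otherwise all three sides of $uvx$ lie on the boundary. The rest of $D$ consists of three branches attached at $u,v,x$, and we may assume that $p_0$ is not in the branch at $x$. Choose a plane through the line, and move this branch by the parahoric subgroup of the plane. This gives an irreducible family of fillings whose general member has $u,v,x$ not collinear. A generic polygon of $Z(D)$ lies on no other component of the polygon space, so the boundaries of these fillings lie in $Z(D)$. Non-collinearity is open, and this contradicts genericity.

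\emph{The map is an embedding.} It remains to check injectivity on centers and midpoints. If two tiles had the same center in $\Delta$, all of their vertices would be within graph distance $2$ of each other in type $B_2$, and $1$ in type $G_2$. The properties listed in \S\ref{sec:distances} exclude this. If two edges in type $G_2$ had the same midpoint, three of their ends would be mutually adjacent in $D$ with collinear images. They would span a tile that is not flat.

\emph{The second metric.} Since the tiles are flat, the ends of a diagonal have images at Euclidean distance at most $|\omega_2|$, hence at distance at most $\omega_2$. So $f$ does not increase $\delta_2$. This holds for every $D$, and the counting argument for (\ref{eq:ineq}) now shows that $f$ preserves $\delta_2$ as well.
\end{proof}

Suppose that $D$, of type $\vec\lambda$, arises from $D'$, of type $\vec\lambda'$, by move (II). Let $N$ and $N'$ be the two heights. Then $N'-N=\hgt(\alpha_1)=1$ for a fork. For a plain tile $N'-N=3$, this being $\hgt(2\omega_1)$ in type $B_2$ and $\hgt(\omega_1)$ in type $G_2$. Let
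\begin{align*}
W\subseteq Y^\circ(\vec\lambda')
\end{align*}
be the set of paths in which the stretch replaced by the move spans a flat copy of the tile. By Lemma \ref{lem:tiles}, $W$ is a bundle over $Y^\circ(\vec\lambda)$ with smooth irreducible fibers of dimension $N'-N$. So $W$ is smooth of codimension $N'-N$. The next statement is proved in \S\ref{sec:proof}.

\begin{Prop}\label{prop:smooth}
For every diskoid $D$, the variety $\Emb(D)$ is smooth of pure dimension $N$, and the differential of $\partial$ is injective on it. If $D$ arises from $D'$ by move (II), then $\partial:\Emb(D')\to Y^\circ(\vec\lambda')$ is transverse to $W$ at the restriction of every embedding of $D$.
\end{Prop}

\begin{Cor}\label{cor:open}
The map $\partial$ takes $\Emb(D)$ isomorphically onto an open subset of $\partial\Fill(D)$, and the preimage of this subset in $\Fill(D)$ is $\Emb(D)$.
\end{Cor}
\begin{proof}
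By Lemma \ref{lem:area}, an embedding is the only filling with its boundary. Since $\Fill(D)$ is projective and $\Emb(D)$ is open in it, $\partial\Emb(D)$ is open in $\partial\Fill(D)$ and $\Emb(D)$ is proper over it. A proper injective map with injective differential is a closed embedding.
\end{proof}

\begin{Thm}\label{thm:geometry}
For every diskoid $D$ of type $\vec\lambda$, the variety $\Emb(D)$ is smooth and $\partial$ maps it isomorphically onto a dense open subset of a top component $Z_D$ of $\Poly(\vec\lambda)$. The map $D\mapsto Z_D$ is a bijection from diskoids to top components. A generic $f\in\Emb(D)$ satisfies $d(f(x),f(y))=d_D(x,y)$ for all vertices $x,y$ of $D$.
\end{Thm}
\begin{proof}
By Proposition \ref{prop:existence}, $D^\sharp$ has an embedding, and so does its subcomplex $D$. By Proposition \ref{prop:smooth} and Corollary \ref{cor:open}, each component of $\Emb(D)$ maps isomorphically onto a dense open subset of a top component. By Lemma \ref{lem:area} these subsets are disjoint, even as $D$ varies. There are as many diskoids as top components, by Theorems \ref{thm:satake} and \ref{thm:webbasis}. So each $\Emb(D)$ is irreducible and $D\mapsto Z_D$ is a bijection.

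For short $D$ the last claim is Proposition \ref{prop:existence}. Suppose that $D$ has $b$ long boundary steps. Then $\dim\Emb(D^\sharp)=N+b$. By Lemma \ref{lem:tiles}(3) the restriction map $\Emb(D^\sharp)\to\Emb(D)$ has fibers of dimension at most $b$. It is therefore dominant, and the claim for $D$ follows from that for $D^\sharp$.
\end{proof}

\begin{Rem}
The description of $Z_D$ does not depend on the marked corner. So the bijection takes rotation of webs to geometric rotation of components.
\end{Rem}

\section{Comparison of the Two Bases}\label{sec:basis}
In this section we prove Theorem B and then pass to arbitrary dominant weights.

\subsection{The Diagonal Entries}\label{sec:diagonal}
Write $w_D=\sum c_{D,D'}[Z_{D'}]$ and $c_D=c_{D,D}$.

\begin{Lem}\label{lem:triangular}
If $c_{D,D'}\neq0$ and $D'\neq D$, then $\area(D')<\area(D)$. Moreover $c_D\neq0$.
\end{Lem}
\begin{proof}
By Proposition \ref{prop:support}, the boundary of an embedding of $D'$ is the boundary of a filling of $D$. Now apply Lemma \ref{lem:area}. The matrix is thus triangular, and it is invertible.
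\end{proof}

\begin{Prop}\label{prop:multiplicative}
For each of the four morphisms $\phi$ there is a constant $\kappa_\phi$ such that $c_D=\kappa_\phi c_{D'}$ whenever $D$ arises from $D'$ by the corresponding move.
\end{Prop}
\begin{proof}
Keep the notation of Proposition \ref{prop:support}, and lift $w_{D'}$ to a class $u\in H^0_{T'}(Y',\IC)$. By Corollary \ref{cor:open}, $\partial\Emb(D')$ is a smooth irreducible open subset of $T'$ lying in $Y^\circ(\vec\lambda')$. Near it, $u$ is $c_{D'}$ times the fundamental class.

For move (I), the cup $\phi$ is a multiple $\kappa_\phi[Z]$ of the only Satake vector of $\Inv(\omega,\omega)$. Locally on $\widehat Y$, the map $\pi$ is a product of $Y(\omega,\omega)\to Y(2\omega)$ with an identity map, and $\widehat\phi$ is external product with the class $\phi$. On the smooth loci an external product of fundamental classes is the fundamental class of the product. Hence $c_D=\kappa_\phi c_{D'}$.

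For move (II), $\pi$ is a closed embedding. The set $W$ is open in $\pi'^{-1}(Y^\circ(\vec\lambda))$, and $\rho=\pi'|_W$ is smooth of relative dimension $N'-N$. Restrict $\widehat\phi$ to $Y^\circ(\vec\lambda)$, apply proper base change, and precompose with extension by zero from $W$. This gives a morphism
\begin{align}\label{eq:trace}
\rho_!\,\CC_W[2N']\longrightarrow\CC_{Y^\circ(\vec\lambda)}[2N].
\end{align}
By adjunction it is an endomorphism of the constant sheaf on the connected variety $W$. So (\ref{eq:trace}) is a scalar $\kappa_\phi$ times integration along the fibers. The scalar can be computed on one fiber, so it depends only on $\phi$.

Choose an open set $U\subseteq Y^\circ(\vec\lambda)$ with $U\cap\partial\Fill(D)=\partial\Emb(D)$. A filling of $D'$ whose boundary lies over $U$ is a filling of $D$ with boundary in $U$. By Corollary \ref{cor:open} it is an embedding of $D$. Hence
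\begin{align*}
S=T'\cap\pi'^{-1}(U)=\{\partial(f|_{D'})\mid f\in\Emb(D)\}.
\end{align*}
The restriction of $u$ to $\pi'^{-1}(U)$ is supported on $S$, which lies in $W$ and is proper over $U$. So its image under $\widehat\phi$ is computed by (\ref{eq:trace}). By the transversality in Proposition \ref{prop:smooth}, the restriction of $u$ to $\rho^{-1}(U)$ is $c_{D'}[S]$. Finally $\rho$ maps $S$ isomorphically onto $\partial\Emb(D)$. Thus $c_D=\kappa_\phi c_{D'}$.
\end{proof}

Each $\kappa_\phi$ is nonzero by Lemma \ref{lem:triangular}, so we may rescale the four morphisms to make every $\kappa_\phi$ equal to $1$. A single tile arises from a tree by one move. So this is the normalization in which $c_D=1$ for single edges and single tiles. We use it from now on.

\begin{Thm}\label{thm:unitriangular}
For every diskoid $D$,
\begin{align*}
w_D=[Z_D]+\sum_{\area(D')<\area(D)}c_{D,D'}\,[Z_{D'}].
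\end{align*}
\end{Thm}
\begin{proof}
The one-point diskoid has $c_D=1$. Apply Proposition \ref{prop:multiplicative} and Lemma \ref{lem:triangular}.
\end{proof}

\subsection{Arbitrary Dominant Weights}
Let $\vec\mu=(\mu^1,\ldots,\mu^r)$ be a sequence of nonzero dominant weights. Write each $\mu^a$ as a sum of fundamental weights, in any order, and let $\vec\lambda$ be the concatenation. Let $0=i_0<\cdots<i_r=n$ be the ends of the blocks. Call a diskoid of type $\vec\lambda$ \emph{taut} if $d_D(p_{i_{a-1}},p_{i_a})=\mu^a$ for all $a$.

The path space of the $a$th block maps isomorphically to $Y^\circ(\mu^a)$ over that orbit. Scale the projection of the block's tensor product onto $V_{\mu^a}$ so that the corresponding map of sheaves is the identity there. Let $P:\Inv(\vec\lambda)\to\Inv(\vec\mu)$ be the product of these projections. The vectors $P(w_D)$ are clasped webs in the sense of \cite{Kup}.

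\begin{Thm}\label{thm:clasped}
Taut diskoids are in bijection with the top components of $\Poly(\vec\mu)$. Writing $\overline Z_D$ for the component of a taut diskoid $D$, we have
\begin{align*}
P(w_D)=[\overline Z_D]+\sum_{\substack{D'\ \mathrm{taut}\\ \area(D')<\area(D)}}c_{D,D'}\,[\overline Z_{D'}].
\end{align*}
\end{Thm}
\begin{proof}
The variety $Y^\circ(\vec\mu)$ is identified with the open subset of $Y^\circ(\vec\lambda)$ on which $d(L_{i_{a-1}},L_{i_a})=\mu^a$ for all $a$. In Borel--Moore homology, $P$ is restriction to this subset. By Theorem \ref{thm:geometry}, $Z_D$ meets it exactly when $D$ is taut. This gives the bijection, and shows that $P[Z_D]$ is $[\overline Z_D]$ for taut $D$ and zero otherwise. Now apply $P$ to Theorem \ref{thm:unitriangular}.
\end{proof}

\begin{Rem}\label{rem:order}
In type $G_2$, area cannot be replaced by the distance order of \cite{FKK}. Let $n=4$ and let $D$ be the rhombus with $d_D(p_0,p_2)=\omega_2$. As an endomorphism of $V\otimes V$, its web is a nonzero multiple of
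\begin{align*}
x\otimes y\longmapsto\sum_i(x\times e_i)\otimes(e^i\times y),
\end{align*}
where $\times$ is the cross product and $e_i,e^i$ are dual weight bases. Take $x=y$ of highest weight. Only the term with $e_i$ of weight zero survives, and it is a nonzero multiple of $x\otimes x$. So $P(w_D)\neq0$ for $\vec\mu=(2\omega_1,2\omega_1)$. Hence $w_D$ involves a component on which $d(L_0,L_2)$ is generically $2\omega_1$, which is larger than $\omega_2$.
\end{Rem}

\section{Proof of Proposition \ref{prop:smooth}}\label{sec:proof}
We show that a nonzero tangent vector killed by $\partial$ and a failure of transversality would give the same kind of function on the tiles of $D$. Nonpositive curvature forces every such function to be trivial.

Let $E=\mathfrak g(\mathcal K)$. For a point $x$ of $\Delta$ let $E_x\subset E$ be the Lie algebra of its parahoric subgroup, and for a bounded set $\Omega$ put $E_\Omega=\bigcap_{x\in\Omega}E_x$. An apartment, with Cartan subalgebra $\mathfrak t$, gives coordinates on $E$. An element has a component in $\mathfrak t(\mathcal K)$, and one scalar coordinate for each affine root, that is, for each closed half-apartment. If $\Omega$ is a nonempty subset of this apartment, then
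\begin{align}\label{eq:coordinates}
\xi\in E_\Omega\iff\begin{array}{l}\text{the Cartan component of $\xi$ lies in $\mathfrak t(\mathcal O)$, and every half-apartment}\\\text{at which $\xi$ has a nonzero coordinate contains $\Omega$.}\end{array}
\end{align}
In particular, $E_\Omega$ is unchanged when $\Omega$ is replaced by its convex hull.

Fix an embedding of $D$ and identify $D$ with its image. For an edge or tile $\tau$, the space $E_\tau$ is then the intersection of the $E_x$ over the vertices of $\tau$.

\subsection{A Rigidity Lemma}

\begin{Lem}\label{lem:rigid}
Assign $\zeta_\tau\in E$ to each tile $\tau$ of $D$, and $0$ to the outer face. Suppose that across every edge $e$ the two values differ by an element of $E_e$. Then $\zeta_\tau\in E_\tau$ for every $\tau$.
\end{Lem}
\begin{proof}
Give each alcove $c$ the value $\zeta_c$ of its tile. Across every panel $b$ the two values differ by an element of $E_b$. Let $\Sigma$ be the union of the closed alcoves with $\zeta_c\notin E_c$. It suffices to show that $\Sigma$ is empty.

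Suppose not, and let $x$ be a point of $\Sigma$ farthest from $p_0$ in the CAT(0) metric of $D$. Any direction at $x$ that makes an angle of at least $\pi/2$ with the direction of $p_0$ leads farther from $p_0$. So $x$ is a vertex of the subdivision, and its link in $\Sigma$ lies in an open ball of radius $\pi/2$ in its link in $D$. The latter is a union of arcs, or a circle of length at least $2\pi$. Hence a maximal run $c_1,\ldots,c_j$ of consecutive alcoves of $\Sigma$ at $x$ has total angle less than $\pi$.

Let $b_0,\ldots,b_j$ be the panels of this run through $x$, with $c_i$ between $b_{i-1}$ and $b_i$. Put $\zeta_i=\zeta_{c_i}$ and $\zeta_0=\zeta_{j+1}=0$. Beyond $b_0$ lies either the outer face or an alcove $c$ with $\zeta_c\in E_c\subseteq E_{b_0}$. The same holds at $b_j$. Therefore
\begin{align*}
\zeta_{i+1}-\zeta_i\in E_{b_i}\qquad(0\leq i\leq j).
\end{align*}
The run is an embedded path of length less than $\pi$ in the link of $x$ in $\Delta$. It is thus a minimal gallery, and lies in an apartment. Use the coordinates (\ref{eq:coordinates}) of this apartment.

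The Cartan components of all the $\zeta_i$ lie in $\mathfrak t(\mathcal O)$. Suppose that $\zeta_i$ has a nonzero coordinate at a half-apartment $A$. This coordinate vanishes for $\zeta_0$ and $\zeta_{j+1}$. So it changes across some $b_h$ with $h<i$ and some $b_{h'}$ with $h'\geq i$, and both panels lie in $A$. They meet at an angle less than $\pi$, so $A$ contains the alcove $c_i$ between them. By (\ref{eq:coordinates}) we get $\zeta_i\in E_{c_i}$, a contradiction.
\end{proof}

\subsection{Tangent Spaces}
The tangent space of $Gr$ at $x$ is $E/E_x$. The form $\langle\xi,\eta\rangle=\operatorname{Res}_{t=0}B(\xi,\eta)\,dt$, with $B$ the Killing form, identifies its linear dual with $E_x$. It identifies the dual of $E/(E_x+E_y)$ with $E_x\cap E_y$.

A pair $(\xi_x,\xi_y)$ is tangent to the $G(\mathcal K)$-orbit of $(x,y)$ exactly when
\begin{align}\label{eq:edge}
\xi_x-\xi_y=0\quad\text{in }E/(E_x+E_y).
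\end{align}
Let $\mathcal T(D)\subseteq\bigoplus_xE/E_x$, with $x$ running over the vertices of $D$, be the subspace defined by (\ref{eq:edge}) on all edges. Let $\mathcal T_0(D)$ be the part with $\xi_{p_0}=0$.

\begin{Lem}\label{lem:tiletangent}
Vectors $\xi_x$ at the vertices of a flat tile satisfy (\ref{eq:edge}) on all of its sides if and only if they are the images of one element of $E$.
\end{Lem}
\begin{proof}
One direction is clear. For the other, work in an apartment containing the tile. The Cartan components agree modulo $\mathfrak t(\mathcal O)$. The coordinate of $\xi_x$ at a half-apartment $A$ is well defined exactly when $x\notin A$. The vertices outside $A$ are consecutive around the tile, so (\ref{eq:edge}) makes these coordinates agree. Take their common value, or $0$ if the tile lies in $A$.
\end{proof}

\subsection{Conclusion of the Argument}
\begin{proof}[Proof of Proposition \ref{prop:smooth}]
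We prove by induction on the number of tiles that $\Emb(D)$ is smooth of pure dimension $N$ with tangent space $\mathcal T_0(D)$. If $D$ is a tree, then $\Emb(D)$ is open in an iterated bundle with one orbit for each edge, and the claim is clear.

Otherwise $D$ arises from $D'$ by attaching a tile $\tau$ along a stretch $x_0,\ldots,x_a$, with new edge $e_0=x_0x_a$. By Lemmas \ref{lem:tiles}(3) and \ref{lem:tiletangent}, the tangent space of $W$ is cut out of that of $Y^\circ(\vec\lambda')$ by condition (\ref{eq:edge}) for $e_0$. So every conormal vector of $W$ has the form
\begin{align*}
\eta(\xi)=\langle\sigma_{e_0},\xi_{x_0}-\xi_{x_a}\rangle,\qquad\sigma_{e_0}\in E_{e_0}.
\end{align*}
Suppose that $\eta$ vanishes on $\mathcal T_0(D')$. For transversality we must show that it vanishes on the tangent space of $Y^\circ(\vec\lambda')$.

The formula for $\eta$ also vanishes on the diagonal image of $E$, hence on all of $\mathcal T(D')$. It therefore factors through the linear map whose kernel defines $\mathcal T(D')$. Orient the edges. Then there are $\sigma_e\in E_e$, for the edges $e$ of $D'$, such that
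\begin{align*}
\sum_{e=xy\text{ in }D}\langle\sigma_e,\xi_x-\xi_y\rangle=0\qquad\text{for all }\xi\in\bigoplus_xE/E_x.
\end{align*}
This says that $\sigma$ is a $1$-cycle of $D$ with coefficients in $E$. Since $D$ is contractible, $\sigma$ is the boundary of a $2$-chain $\zeta$, and $\zeta$ satisfies the hypothesis of Lemma \ref{lem:rigid}. The edge $e_0$ separates $\tau$ from the outer face, so $\sigma_{e_0}=\pm\zeta_\tau\in E_\tau$. Thus $\sigma_{e_0}$ lies in every $E_{x_i}$, and we may write
\begin{align*}
\eta(\xi)=\sum_{i=1}^a\langle\sigma_{e_0},\xi_{x_{i-1}}-\xi_{x_i}\rangle.
\end{align*}
By (\ref{eq:edge}) each term vanishes on the tangent space of $Y^\circ(\vec\lambda')$. This proves transversality.

Now $\Emb(D)$ is open in the preimage of $W$ in $\Emb(D')$. So it is smooth of dimension $N'-(N'-N)=N$, with tangent space $\mathcal T_0(D)$. This completes the induction.

Finally, let $\xi\in\mathcal T_0(D)$ vanish at all boundary vertices. By Lemma \ref{lem:tiletangent}, on each tile $\tau$ it is the image of some $\zeta_\tau\in E$. These elements satisfy the hypothesis of Lemma \ref{lem:rigid}. So $\zeta_\tau\in E_\tau$, and $\xi$ vanishes at the vertices of every tile. Every interior vertex belongs to a tile, and hence $\xi=0$.
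\end{proof}

\begin{thebibliography}{FKK}

\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[Akh]{Akh} T. Akhmejanov, \emph{Non-elliptic webs and convex sets in the affine building}, arXiv:2004.13803.

\bibitem[BGL]{BGL} P. Baumann, S. Gaussent, and P. Littelmann, \emph{Bases of tensor products and geometric Satake correspondence}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem[Che]{Che} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. \textbf{24} (2000), 125--179.

\bibitem[Fon]{Fon} B. Fontaine, \emph{Generating basis webs for $SL_n$}, Adv. Math. \textbf{229} (2012), 2792--2817.

\bibitem[FK]{FK} B. Fontaine and J. Kamnitzer, \emph{Cyclic sieving, rotation, and geometric representation theory}, Selecta Math. \textbf{20} (2014), 609--625.

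\bibitem[FKK]{FKK} B. Fontaine, J. Kamnitzer, and G. Kuperberg, \emph{Buildings, spiders, and geometric Satake}, Compos. Math. \textbf{149} (2013), 1871--1912.

\bibitem[GS]{GS} A. Goncharov and L. Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. \textbf{202} (2015), 487--633.

\bibitem[Hag]{Hag} C. Hagemeyer, \emph{Spiders and generalized confluence}, arXiv:1809.10338.

\bibitem[Hai]{Hai} T. J. Haines, \emph{Structure constants for Hecke and representation rings}, Int. Math. Res. Not. (2003), no. 39, 2103--2119.

\bibitem[JS]{JS} T. Januszkiewicz and J. \'Swiatkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{104} (2006), 1--85.

\bibitem[Kup]{Kup} G. Kuperberg, \emph{Spiders for rank 2 Lie algebras}, Comm. Math. Phys. \textbf{180} (1996), 109--151.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

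\bibitem[Wes]{Wes} B. W. Westbury, \emph{Enumeration of non-positive planar trivalent graphs}, J. Algebraic Combin. \textbf{25} (2007), 357--373.

\end{thebibliography}

\end{document}
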